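\documentclass[12pt]{article}
\begin{document}
\parskip 10pt plus 1pt
\title{Uniqueness and Stability of the 't Hooft-Polyakov Monopole and the
Vacuum Expectation Value of the Higgs field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\baselineskip=20pt
\begin{abstract}
The 't Hooft ansatz for the gauge field, with no ansatz for the Higgs field,
is shown to admit exactly one regular monopole (up to the sign of the Higgs
field) for every Higgs self-coupling $\lambda\geq0$. The constant $A$ in the
vacuum expectation value $A/e$ is then fixed by the gauge field at any one
radius, and obeys explicit two-sided bounds independent of $\lambda$. The
monopole is also proved to be linearly stable against all perturbations,
spherical or not, for every $\lambda>0$. Its only zero modes are translations
and gauge transformations. Earlier proofs of stability required small $\lambda$.
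\end{abstract}
\newpage

Bhattacharyya and Gangopadhyay [1] used a lagrangian with a spacetime dependent
factor $\Lambda$ to study the 't Hooft-Polyakov monopole [2]. Working at
$r\rightarrow\infty$, where $\Lambda$ is constant, and imposing
$B_i=D_i\phi=\alpha_i\phi$, they obtained the Higgs field $\phi$ from the gauge
field and found the vacuum expectation value $a=A/e$. Their $A$ is an
undetermined constant of integration. Here we drop both conditions and solve
the problem at every radius and for every self-coupling $\lambda$. We will show
that the monopole is unique, that $A$ can be read off from one value of the
gauge field, and that no perturbation lowers the energy at second order.

Much is known for $\lambda=0$. The solution is explicit and minimises the
energy [3], it is unique among spherical solutions [4], and its zero modes have
been classified [5]. For every $\lambda>0$ and $a>0$ a smooth spherical monopole
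exists [6], and McLeod and Wang [7] constructed one with monotone profiles.
Accurate numerical solutions [8] and series representations [9] are available,
but we know of no proof of uniqueness for general $\lambda$. Stability against
non-spherical perturbations was found numerically by Baacke [10]. Androulakis
and Dostoglou [11] proved it, and classified the zero modes, for sufficiently
small $\lambda$. The recent gluing construction of Badran [12] still uses this
result with that restriction. Of these results we shall need only existence and
the explicit solution at $\lambda=0$. We begin with the equations of the
formalism of [1].

Take $L'=L\Lambda$, where $L$ is the $SO(3)$ Georgi-Glashow lagrangian with gauge
coupling $e$ and potential $(\lambda/4)(\phi^2-a^2)^2$. Put
$\Phi=e\phi$, $A=ea>0$ and $\kappa=\lambda/e^2\geq0$. Absorb the coupling in the
gauge field ${\cal W}_i$, so that $D_i=\partial_i+{\cal W}_i\times$ and
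$F_{ij}=\partial_i{\cal W}_j-\partial_j{\cal W}_i+{\cal W}_i\times{\cal W}_j$.
Static, purely magnetic fields have the energy
$$E={1\over e^2}\int d^3x\,\Lambda\left[{1\over4}|F_{ij}|^2+{1\over2}|D_i\Phi|^2
+{\kappa\over4}(|\Phi|^2-A^2)^2\right]\eqno(1)$$
and obey
$$\Lambda^{-1}D_j(\Lambda F_{ji})=\Phi\times D_i\Phi\eqno(2a)$$
$$\Lambda^{-1}D_i(\Lambda D_i\Phi)=\kappa(|\Phi|^2-A^2)\Phi\eqno(2b)$$
We let $\Lambda=\Lambda(r)$ be smooth and positive, with
$r\Lambda'/\Lambda\rightarrow0$ at infinity. With $n=x/r$, the 't Hooft ansatz
for the gauge field is
$${\cal W}_i=(K(r)-1)\,n\times\partial_in\eqno(3)$$
By a {\it monopole} we mean a solution of $(2)$, smooth on ${\bf R}^3$, with
gauge field $(3)$ and
$$K\rightarrow0\enskip,\enskip|\Phi|\rightarrow A\qquad(r\rightarrow\infty)\eqno(4)$$
Smoothness makes $K$ a smooth even function of $r$ with $K(0)=1$. Nothing is
assumed about the form of $\Phi$, or about signs or monotonicity.

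The left side of $(2a)$ equals ${\cal J}(r)\,n\times\partial_in$, where
$${\cal J}=K''+(\Lambda'/\Lambda)K'+K(1-K^2)/r^2\eqno(5)$$
Suppose ${\cal J}\equiv0$. Then $K$ and $K'$ never vanish together. So for large
$r$ the quantity $r^2K'^2+K^2-K^4/2$ is positive, and its derivative
$2rK'^2(1-r\Lambda'/\Lambda)$ is non-negative. Hence $r|K'|$ eventually exceeds a
positive constant, which contradicts $K\rightarrow0$.

There is therefore a spherical shell on which ${\cal J}\neq0$. On it, $(2a)$
shows that $\Phi$ is orthogonal to all the vectors $n\times\partial_in$. Thus
$\Phi=hn$ there, and $(2a)$ becomes $h^2K={\cal J}$, so that $h$ depends only on
$r$. For any rotation $R$, the field $R\Phi(R^{-1}x)$ also solves $(2b)$. Its
difference $d$ from $\Phi$ vanishes on the shell and obeys
$|\Delta d|\leq{\rm const}\,(|d|+|\nabla d|)$ on every ball. By the unique
continuation theorem [13], such a function vanishes everywhere. So
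$\Phi=h(r)n$ in all of space, with $h$ smooth and odd, and
$$h^2K=K''+(\Lambda'/\Lambda)K'+K(1-K^2)/r^2\eqno(6)$$

Read $(6)$ as a linear equation $K''+(\Lambda'/\Lambda)K'=c(r)K$, with
$c\rightarrow A^2$. For $0<\epsilon<A$ and $r_0$ large, the functions
$e^{-(A\mp\epsilon)(r-r_0)}$ are a supersolution and a subsolution on
$[r_0,\infty)$. By the maximum principle $K(r_0)\neq0$, and $K/K(r_0)$ lies
between them. The decay law familiar for $\Lambda=1$ thus holds in general:
$$A=-\lim_{r\rightarrow\infty}r^{-1}\ln|K(r)|\eqno(7)$$
To obtain results at finite $r$ we now take $\Lambda=1$ everywhere. We treat
first the gauge fields $(3)$ and then perturbations with no symmetry.

{\bf Case I}

Let the gauge field be of the form $(3)$. Put $H=rh$ and $q=\kappa(A^2-h^2)$.
The equations are
$$r^2K''=K(K^2-1+H^2)\eqno(8a)$$
$$(r^2h')'=(2K^2-r^2q)h\enskip,\enskip{\rm i.e.}\enskip r^2H''=(2K^2-r^2q)H\eqno(8b)$$
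By $(8a)$, $K^2$ cannot have a maximum greater than 1. By $(8b)$, $h^2$ is
subharmonic wherever it exceeds $A^2$. So $(4)$ gives $K^2\leq1$ and
$h^2\leq A^2$, and hence $q\geq0$. We first exclude radial excitations.

(a) Let $P=h'^2/2-\kappa(A^2-h^2)^2/4$. From $(8b)$,
$$P'=-{2h'^2\over r}+{2K^2hh'\over r^2}\eqno(9a)$$
$$\left(P+{h^2\over r^2}\right)'
=-{2\over r}\left[h'^2-(1+K^2){hh'\over r}+{h^2\over r^2}\right]\leq0\eqno(9b)$$
Since $\liminf P\geq0$ at infinity, $P+h^2/r^2\geq0$ everywhere. Suppose
$h(r_0)=0$ with $r_0>0$. Then $h'(r_0)\neq0$, and as $h(0)=0$ there is a last
zero $r_1>0$ of $h'$ before $r_0$. On $(r_1,r_0)$ we have $hh'<0$. So $(9a)$
gives $P(r_0)<P(r_1)\leq0$, a contradiction. Thus $h$ has no zero for $r>0$.
Using the symmetry $\Phi\rightarrow-\Phi$ we take $h>0$.

(b) Suppose $H'(r_0)\leq0$ with $r_0>0$. Then $h'(r_0)<0$. Let $r_1>0$ again be
the last zero of $h'$ before $r_0$, and put $\omega=\pi/(2r_0)$. If
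$q(r_0)\leq\omega^2$, then $q\leq\omega^2$ on $[r_1,r_0]$, and there
$$(H'\sin\omega r-\omega H\cos\omega r)'=(H''+\omega^2H)\sin\omega r\geq0$$
But the function differentiated here equals
$h(r_1)(\sin\omega r_1-\omega r_1\cos\omega r_1)>0$ at $r_1$, and equals
$H'(r_0)\leq0$ at $r_0$. Therefore $r_0^2q(r_0)>\pi^2/4>2$, and $(8b)$ gives
$H''(r_0)<0$. As this holds at every point where $H'\leq0$, $H'$ remains negative
beyond $r_0$. This contradicts $H\rightarrow\infty$. So $H'>0$ for $r>0$.

(c) Suppose $K^2$ has a local maximum $K_0^2>0$ at $r_0>0$. By $(8a)$,
$K_0^2<1$. So there is $r_1\in(0,r_0)$ with $K^2(r_1)=K_0^2$ and $K^2\leq K_0^2$
on $[r_1,r_0]$. On this interval
$$\left[r^2K'^2-{1\over2}(1-K^2)^2+(K_0^2-K^2)H^2\right]'
=2rK'^2+2(K_0^2-K^2)HH'\geq0$$
Yet the bracket is at least as large at $r_1$ as at $r_0$. So $K$ is constant on
the interval, and by $(8a)$ so is $H$. This contradicts (b). Since
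$K\rightarrow0$, the absence of such maxima means that $K^2$ is non-increasing. A
zero of $K$ would then force $K\equiv0$, so $K>0$ and $K'\leq0$.

(d) Suppose $h$ has a local maximum $h_0$ at $r_0>0$. By $(8b)$, $q(r_0)>0$ and
$h_0<A$. So there is $r_1>r_0$ with $h(r_1)=h_0$ and $h\leq h_0$ on $[r_0,r_1]$.
On this interval
$$\left[P+(h_0^2-h^2){K^2\over r^2}\right]'
=-{2h'^2\over r}+(h_0^2-h^2)\left({K^2\over r^2}\right)'\leq0$$
The bracket is again at least as large at $r_1$ as at $r_0$. So $h$ is constant
on the interval, and by $(8b)$ so is $K/r$. This contradicts (c). Hence
$h'\geq0$.

Strictness follows as in [7]. At a zero of $K'$ we would have $K''=0$ and
$r^2K'''=2KHH'>0$, against $K'\leq0$. At a zero of $h'$ we would have $h''=0$ and
$h'''=2h(K^2/r^2)'<0$, against $h'\geq0$. Thus {\it every} monopole obeys
$$0<K<1\enskip,\enskip K'<0\enskip,\enskip0<h<A\enskip,\enskip h'>0
\qquad(r>0)\eqno(10)$$

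(e) The Bogomolny equations state that $X=r^2h'-1+K^2$ and $Z=K'+hK$ vanish. In
general $(8)$ gives
$$X'=2KZ-r^2qh\enskip,\enskip Z'=hZ+KX/r^2\eqno(11a)$$
Suppose $Z<0$ somewhere. The function $Z\exp(-\int_0^rh)$ vanishes at the origin,
so at some $r_0$ both it and its derivative are negative. There $X<0$ and $Z<0$.
By $(11a)$ both then keep decreasing. So $K'\leq Z(r_0)<0$ for all $r>r_0$,
which contradicts $K>0$. Hence $Z\geq0$. At a zero of $Z$ with $r>0$ we would
have $Z'=X=0$ and $Z''=-qhK$, which is impossible if $\kappa>0$. Therefore
$$\gamma\equiv-K'/K\leq h\enskip,\enskip{\rm with}\enskip\gamma<h\enskip
{\rm for}\enskip\kappa>0\enskip,\enskip r>0\eqno(11b)$$

(f) We shall use the following form of the maximum principle. Let $f\geq0$ be
smooth and even in $r$, with $f(0)=0$ and
$$f''\leq(2/r^2+c)f\eqno(12)$$
for a constant $c\geq0$. Then $g=f/r^2$ obeys $g''+4g'/r\leq cg$, i.e.
$\Delta g\leq cg$ on ${\bf R}^5$. So either $f\equiv0$, or $f/r^2>0$ on
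$[0,\infty)$, the origin included. Both $1-K$ and $H$ satisfy $(12)$ with $c=0$.
Their Taylor series therefore begin with positive multiples of $r^2$.

Now take two monopoles $(K_1,H_1)$ and $(K_2,H_2)$ with the same $A$ and with
$\kappa_1\geq\kappa_2$. We compare them by the sliding method [14], using
dilatations in place of translations. By $(10)$ we can define $\sigma(r)$ and
$\tau(r)$ through
$$K_1(\sigma r)=K_2(r)\enskip,\enskip H_1(\tau r)=H_2(r)$$
These functions are continuous. They have finite positive limits at $r=0$ by the
last paragraph, and tend to 1 at infinity by $(7)$ and $(4)$. Let $s\geq1$ be
the largest value taken by either of them on the compact interval $[0,\infty]$.

The functions $\bar K(r)=K_1(sr)$ and $\bar H(r)=H_1(sr)=r\bar h(r)$ solve $(8)$
with $q$ replaced by $\bar q=\kappa_1(s^2A^2-\bar h^2)$. By the choice of $s$,
$U=K_2-\bar K\geq0$ and $V=\bar H-H_2\geq0$. Subtracting the equations,
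$$r^2U''=(K_2^2+K_2\bar K+\bar K^2-1+H_2^2)U-\bar K(\bar H+H_2)V$$
$$r^2V''=2\bar K^2V-2H_2(K_2+\bar K)U+r^2(q_2H_2-\bar q\bar H)$$
Since $\bar h<sA$, we have $\bar q\geq0$ and
$\bar q\geq\kappa_2(A^2-\bar h^2)$. Consequently
$$q_2H_2-\bar q\bar H\leq(q_2-\bar q)H_2\leq\kappa_2h_2(\bar h+h_2)V$$
So $U$ and $V$ both satisfy $(12)$.

If $s>1$, neither vanishes identically, because $\sigma,\tau\rightarrow1$. Then
$U/r^2$ and $V/r^2$ are positive on $[0,\infty)$. This says that $\sigma<s$ and
$\tau<s$ on all of $[0,\infty]$, contrary to the choice of $s$. Hence $s=1$ and
$$K_1\leq K_2\enskip,\enskip h_1\geq h_2\eqno(13)$$
If $U\equiv0$, then $(8)$ gives $H_1=H_2$ and $\kappa_1=\kappa_2$. So for
$\kappa_1>\kappa_2$ we have $K_1<K_2$ at every $r>0$.

For $\kappa_1=\kappa_2$ we may exchange the two monopoles in $(13)$, so they
coincide. By scaling, $K(r)={\cal K}_\kappa(Ar)$, where ${\cal K}_\kappa$ is the
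profile for $A=1$ and decreases strictly from 1 to 0. At $\kappa=0$ one has [3]
${\cal K}_0(x)=x/\sinh x$ and $h=A\coth Ar-1/r$. Thus $(13)$ gives
$K\leq{\cal K}_0(Ar)$ and $h>A-1/r$ for every $\kappa$. Integrating $(11b)$ gives
$K>e^{-Ar}$. With the existence theorem [6] we arrive at our first main result.

{\it For every $\lambda\geq0$ and $a>0$ there is exactly one monopole, up to the
sign of $\phi$. At every $r>0$ its gauge field determines the Higgs field and
the vacuum expectation value:}
$$\phi=\pm{n\over e}\left[{K''\over K}+{1-K^2\over r^2}\right]^{1/2}\enskip,\enskip
a={A\over e}={{\cal K}_\kappa^{-1}(K(r))\over er}\eqno(14)$$
{\it Whatever the value of $\lambda$,}
$$|\phi(r)|<a<|\phi(r)|+{1\over er}\eqno(15a)$$
$${1\over er}\ln{1\over K(r)}<a\leq{{\cal K}_0^{-1}(K(r))\over er}\eqno(15b)$$
{\it with equality in $(15b)$ if and only if $\lambda=0$.}

The solution at $\lambda=0$ shows that the coefficient of $1/(er)$ in $(15a)$
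cannot be reduced. The ratio of the two bounds in $(15b)$ tends to 1 as
$r\rightarrow\infty$. The limit of $(15a)$ at infinity is the result $a=A/e$ of
[1]. However, the approach to $A/e$ is always from below, so the correction
$+1/(er)$ found there does not occur for a regular monopole. Also, $D_i\Phi$ has
the component $hK\partial_in$ orthogonal to $\Phi$. The condition
$D_i\phi=\alpha_i\phi$ can therefore hold only asymptotically.

{\bf Case II}

Let $\kappa>0$, and perturb the monopole to
$({\cal W}_i+\epsilon u_i,\Phi+\epsilon\psi)$. We require only that $(u,\psi)$
lie in the Sobolev space ${\sf H}^1$ of fields which are square integrable
together with their first derivatives. The second variation of $e^2E$ is
$$Q=\int d^3x\Big[{1\over2}|D_iu_j-D_ju_i|^2+|D_i\psi+u_i\times\Phi|^2
+F_{ij}\cdot(u_i\times u_j)$$
$$+2D_i\Phi\cdot(u_i\times\psi)-q|\psi|^2+2\kappa(\Phi\cdot\psi)^2\Big]\eqno(16)$$
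By $(7)$, $(8a)$ and $(11b)$, the functions $K$, $K'$ and $K''$ decay
exponentially. Integrating $(8b)$ then shows that $r^2h'$ and $\int r^2q\,dr$ are
bounded. So the coefficients in $(16)$ are bounded, and $Q$ is continuous on
${\sf H}^1$. The three translations and the gauge transformations,
$$(u_i,\psi)=(F_{li},D_l\Phi)\enskip,\enskip
(u_i,\psi)=(D_i\xi,\Phi\times\xi)\eqno(17)$$
solve the linearised equations, and the translations lie in ${\sf H}^1$. Adding
any field $(17)$ that lies in ${\sf H}^1$ leaves $Q$ unchanged.

Let $t_\alpha$ $(\alpha=1,2)$ be an oriented orthonormal frame on the unit
sphere, $\nabla$ the covariant derivative of that sphere, and $J=n\times$.
Angular components will refer to the unit sphere. For a function $f$ and a
tangent vector ${\bf v}$, $(3)$ gives $D_r=\partial_r$ and
$$D_\alpha(fn+{\bf v})=(\nabla_\alpha f-K{\bf v}_\alpha)n
+\nabla_\alpha{\bf v}+Kft_\alpha\eqno(18a)$$
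$$F_{12}=(K^2-1)n\enskip,\enskip F_{r\alpha}=K'Jt_\alpha\enskip,\enskip
D_r\Phi=h'n\enskip,\enskip D_\alpha\Phi=hKt_\alpha\eqno(18b)$$
Write the general perturbation as
$$u_r=\tilde pn+J{\bf w}\enskip,\enskip u_\alpha={\bf b}_\alpha n+JC_\alpha
\enskip,\enskip\psi=\tilde\eta n+{\bf y}\eqno(19)$$
where ${\bf w},{\bf b},{\bf y},C_1,C_2$ are tangent vectors. We regard $C$ as the
tensor $C_\alpha\cdot t_\beta$, with ${\rm curl}\,C=\nabla_1C_2-\nabla_2C_1$ and
${\rm div}\,C=\nabla_\alpha C_\alpha$. Then
$$D_1u_2-D_2u_1=({\rm curl}\,{\bf b}+K\,{\rm tr}\,C)n
+J({\rm curl}\,C-K{\bf b})\eqno(20a)$$
$$u_\alpha'-D_\alpha u_r=({\bf b}'-\nabla\tilde p+KJ{\bf w})_\alpha n
+J(C_\alpha'-\nabla_\alpha{\bf w}+K\tilde pJt_\alpha)\eqno(20b)$$
$$\psi'+u_r\times\Phi=\tilde\eta'n+{\bf y}'+h{\bf w}\eqno(20c)$$
$$D_\alpha\psi+u_\alpha\times\Phi=(\nabla\tilde\eta-K{\bf y})_\alpha n
+\nabla_\alpha{\bf y}+K\tilde\eta t_\alpha+hC_\alpha\eqno(20d)$$
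In the measure $dr\,d\Omega$, the integrand of $Q$ is the sum of the squares of
these four expressions, with weights $r^{-2},1,r^2,1$, plus
$${2(K^2-1)\over r^2}\det C+2K'(\tilde p\,{\rm tr}\,JC-{\bf b}\cdot J{\bf w})
-2r^2h'\,{\bf w}\cdot{\bf y}$$
$$+2hK({\bf b}\cdot J{\bf y}+\tilde\eta\,{\rm tr}\,C)
-r^2q(\tilde\eta^2+|{\bf y}|^2)+2\kappa H^2\tilde\eta^2\eqno(20e)$$
We shall also need $G=D_iu_i+\Phi\times\psi$, which is given by
$$r^2G=[(r^2\tilde p)'+{\rm div}\,{\bf b}-K\,{\rm tr}\,JC]n
+J[(r^2{\bf w})'+{\rm div}\,C-KJ{\bf b}+r^2h{\bf y}]\eqno(20f)$$

Let $Y$ run over a real orthonormal basis of spherical harmonics. For degree $j$
put $\ell=j(j+1)$, $N=(\ell-2)/2$ and
$T_\alpha=\nabla_\alpha\nabla Y+(\ell/2)Yt_\alpha$. The tensor $T$ is symmetric
and traceless, and vanishes for $j\leq1$. One has
$${\rm curl}\,(Yt)=J\nabla Y\enskip,\enskip{\rm curl}\,T=NJ\nabla Y\enskip,\enskip
{\rm div}\,T=-N\nabla Y\enskip,\enskip{\rm curl}\,J\nabla Y=-\ell Y$$
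$$\int|\nabla Y|^2d\Omega=\ell\enskip,\enskip
\int|T|^2d\Omega=-2\int\det T\,d\Omega=\ell N\eqno(21)$$
Every perturbation is a sum of partial waves of two types, with amplitudes
depending on $r$. The {\it even} type has $\tilde p=0$ and
$$C_\alpha=kYt_\alpha+mT_\alpha\,,\enskip{\bf b}=bJ\nabla Y\,,\enskip
{\bf w}=w\nabla Y\,,\enskip{\bf y}=y\nabla Y\,,\enskip\tilde\eta=\eta Y\eqno(22a)$$
The {\it odd} type has $\tilde\eta=0$ and
$$C_\alpha=J(kYt_\alpha+mT_\alpha)\,,\enskip{\bf b}=-b\nabla Y\,,\enskip
{\bf w}=wJ\nabla Y\,,\enskip{\bf y}=yJ\nabla Y\,,\enskip\tilde p=pY\eqno(22b)$$
The amplitude $m$ is absent for $j\leq1$, and $b,w,y$ are absent for $j=0$.

The monopole is invariant under simultaneous rotations of space and isospace. It
is also invariant under the inversion
$({\cal W}_i,\Phi)(x)\rightarrow-({\cal W}_i,\Phi)(-x)$, under which the two
types have opposite parity for given $j$. Distinct partial waves are therefore
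orthogonal, both in ${\sf H}^1$ and with respect to $Q$.

Smooth fields with compact support away from the origin are dense in
${\sf H}^1({\bf R}^3)$. We may thus compute with such amplitudes and drop total
derivatives. Each lower bound obtained below has a non-negative integrand, so by
Fatou's lemma it remains valid for all partial waves in ${\sf H}^1$.

(a) Consider an odd wave. Subtract the gauge transformation with
$$\xi=\xi_nn+\xi_\perp\enskip,\enskip\xi_\perp=-{J{\bf y}\over h}\enskip,\enskip
\xi_n={{\rm tr}\,JC-{\rm div}\,\xi_\perp\over2K}\eqno(23)$$
This is possible by $(10)$, and by $(18a)$ it makes $y=k=0$. In terms of the new
amplitudes and $v=Kb-Nm$, equations $(20)$ and $(21)$ give
$$Q=\int dr\Big\{\ell(b'+p+Kw)^2+2(Kp+\ell w/2)^2
+\ell\Big[{v^2\over r^2}+2\gamma vw+H^2w^2\Big]$$
$$+\ell N\Big[(m'-w)^2+2\gamma mw
+\Big(h^2+{1-K^2\over r^2}\Big)m^2\Big]\Big\}$$
Here we have written $-K'b=\gamma(v+Nm)$. By $(8a)$,
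$\gamma'=\gamma^2-h^2+(1-K^2)/r^2$. The last square bracket is therefore
$$(m'-w-\gamma m)^2+2(h^2-\gamma^2)m^2+(\gamma m^2)'$$
and so
$$Q=\int dr\Big\{\ell(b'+p+Kw)^2+2(Kp+\ell w/2)^2+\ell(v/r+r\gamma w)^2$$
$$+\ell N(m'-w-\gamma m)^2+(h^2-\gamma^2)(\ell r^2w^2+2\ell Nm^2)\Big\}\eqno(24)$$
By $(11b)$ every term is non-negative, and $Q=0$ forces $w=m=b=p=0$.

So the odd part of any perturbation has $Q\geq0$. If $Q=0$, then for $r>0$ it is
the gauge transformation $(23)$, since this holds for each of its partial waves.
In that case $|\nabla|\xi||\leq|u|\in L^6$, so $\xi$ is bounded near the origin
and extends across it.

(b) Consider next the even part of a perturbation. By $(20f)$, its $G$ is a sum
of radial multiples of the fields $J\nabla Y$. The operator $-D_iD_i+h^2$ is
invertible from ${\sf H}^2$ to $L^2$, because its essential spectrum begins at
$A^2$ and it has no zero mode. It commutes with rotations and inversion. So
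$\xi=(-D_iD_i+h^2)^{-1}G$ is a sum of the same kind, and in particular is
orthogonal to $n$. Adding $(D_i\xi,\Phi\times\xi)$, which is even, then changes
$G$ by $D_iD_i\xi-h^2\xi=-G$.

We can thus arrange $G=0$ without changing $Q$. It is therefore enough to study
$\hat Q=Q+\int|G|^2d^3x$ on unconstrained even waves. From $(20)$ and $(21)$,
$$\hat Q=\int dr\Big\{{1\over r^2}\Big[(2Kk-\ell b)^2+\ell(k+Nm-Kb)^2
+(K^2-1)(2k^2-\ell Nm^2)\Big]$$
$$+\ell(b'+Kw)^2+2(k'+\ell w/2)^2+\ell N(m'-w)^2-2\ell K'bw$$
$$+r^2\eta'^2+\ell r^2(y'+hw)^2+\ell(\eta-Ky)^2+2(K\eta+hk-\ell y/2)^2+\ell N(y+hm)^2$$
$$-2\ell r^2h'wy+2hK(\ell by+2\eta k)-r^2q(\eta^2+\ell y^2)+2\kappa H^2\eta^2$$
$$+{\ell\over r^2}\Big[(r^2w)'+k-Nm+Kb+r^2hy\Big]^2\Big\}\eqno(25)$$
Put $\mu=\sqrt{\ell/2}$ and
$$(f_1,\ldots,f_6)=(-\sqrt2\,k,\ -\sqrt\ell\,b,\ \sqrt\ell\,rw,\ r\eta,\
\sqrt\ell\,ry,\ -\sqrt{\ell N}\,m)$$
In the cross terms of $(25)$, derivatives of the amplitudes occur only in the
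combinations $(kw)'$, $(mw)'$, $(bw)'$ and $(yw)'$. Integrating by parts we get
$$\hat Q=\int dr\Big[\sum_if_i'^2+{M_\ell(f)\over r^2}\Big]\eqno(26a)$$
where
$$M_\ell=(\ell-1+3K^2+H^2)f_1^2+(\ell+2K^2)f_2^2+(\ell+1+K^2+H^2)f_3^2$$
$$+(\ell+2K^2+2\kappa H^2-r^2q)f_4^2+(\ell-1+K^2+H^2-r^2q)f_5^2$$
$$+(\ell-1-K^2+H^2)f_6^2-4\sqrt N\,f_6(Kf_2-f_3)$$
$$-4\mu f_1(Kf_2+f_3)-4\sqrt2\,\mu Kf_4f_5-4(K-rK')f_2f_3$$
$$-4\sqrt2\,KHf_1f_4-4KHf_2f_5-4r^2h'f_3f_5\eqno(26b)$$

We shall factor out a positive solution in the lowest waves and compare the
higher waves with $j=1$. This strategy is the one used for vortices by Mironescu
and by Gustafson and Sigal [15]. Let $M_{il}$ be the symmetric matrix of
$(26b)$. Suppose that functions $z_i>0$ satisfy
$-z_i''+r^{-2}\sum_lM_{il}z_l=\rho_i$. Writing $f_i=z_ig_i$ and integrating by
parts gives
$$\hat Q=\int dr\Big[\sum_i(z_i^2g_i'^2+\rho_iz_ig_i^2)
-{1\over r^2}\sum_{i<l}M_{il}z_iz_l(g_i-g_l)^2\Big]\eqno(27)$$
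For $j\leq1$ there is no $f_6$, and by $(10)$ all the off-diagonal $M_{il}$ are
then non-positive.

(c) For $j=0$ only $f_1$ and $f_4$ occur. Applying $r\,d/dr$ to $(8)$ shows that
we may take
$$z_1=-\sqrt2\,rK'\enskip,\enskip z_4=rH'\enskip,\enskip
\rho_1=0\enskip,\enskip\rho_4=2\kappa A^2H\eqno(28a)$$
Since $\rho_4>0$ and $M_{14}<0$, $(27)$ gives $\hat Q>0$ unless the wave vanishes.

(d) For $j=1$, inserting $(18b)$ in the translation $(17)$ gives, up to
normalisation, $k=K'$, $b=(K^2-1)/r$, $w=-K'/r$, $\eta=h'$ and $y=hK/r$. The
corresponding $f_i$ are
$$(z_1,\ldots,z_5)=\left(-\sqrt2\,K',\ \sqrt2\,{1-K^2\over r},\ -\sqrt2\,K',\
rh',\ \sqrt2\,hK\right)\eqno(28b)$$
These are positive by $(10)$. Substitution in $(26b)$, using $(8)$ and its first
derivative, gives $\rho_i=0$ for all five. So $\hat Q\geq0$ by $(27)$. As
$M_{12},M_{13},M_{14},M_{45}$ are strictly negative, $\hat Q=0$ requires all the
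$g_i$ to equal one constant. The wave is then a translation.

(e) For $j\geq2$ we have $N=\mu^2-1\geq2$. The term $f_3f_6$ now has the wrong
sign for $(27)$. However, with $S_\pm=Kf_2\pm f_3$, there is the identity
$$M_\ell(f_1,\ldots,f_6)-M_2(f_1,\ldots,f_5)
=\Big[2Nf_1^2-4(\mu-1)f_1S_++NS_+^2\Big]$$
$$+\Big[2N(f_4^2+f_5^2)-4\sqrt2(\mu-1)Kf_4f_5\Big]+2(\sqrt N\,f_6-S_-)^2$$
$$+(N-2)S_-^2+2N(1-K^2)f_2^2+(1-K^2+H^2)f_6^2\eqno(29)$$
Both square brackets are positive definite, because $K<1$ and
$N=(\mu+1)(\mu-1)>\sqrt2(\mu-1)$. Hence the right side is positive unless all the
$f_i$ vanish. The form $(26a)$ built from $M_2$ and $f_1,\ldots,f_5$ is
non-negative by (d). So $\hat Q$ is at least the integral of $(29)$ divided by
$r^2$, and $\hat Q>0$ for every non-zero wave with $j\geq2$.

Steps (a) to (e) cover all partial waves and give our second main result.

{\it For every $\lambda>0$, the second variation of the energy at the
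't Hooft-Polyakov monopole is non-negative on all perturbations in ${\sf H}^1$.
It vanishes exactly when the perturbation is the sum of a translation and an
infinitesimal gauge transformation.}

In particular, the linearised static equations have no other solutions in
${\sf H}^1$. At fixed $a$ and $\lambda$ the monopole has no infinitesimal
deformation in this class, spherical or not, that changes its shape. The gauge
transformations here include the $U(1)$ rotation which tends to a constant at
infinity.

These results have definite limits. Equations $(6)$ and $(7)$ hold for variable
$\Lambda(r)$, but the two main results assume that $\Lambda$ is constant.
Uniqueness refers to gauge fields of the form $(3)$, and we have not proved that
the monopole is the absolute minimum of the energy among all fields of unit
charge. Finally, $(14)$ relates $a$ to a length measured in the gauge field. The
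classical equations cannot supply a numerical value of $a$ without such a
length, since a dilatation takes a monopole with one value of $a$ to a monopole
with any other.

In conclusion, the 't Hooft ansatz for the gauge field leads to a single
monopole for each value of the Higgs self-coupling. The constant in $a=A/e$ is
given by $(14)$ at any radius, and is confined by $(15)$ even when $\lambda$ is
unknown. The linear stability of this monopole and the absence of extra zero
modes, previously proved only near the Bogomolny limit, hold for all $\lambda>0$.

\begin{thebibliography}{99}
\bibitem{1} R. Bhattacharyya and D. Gangopadhyay, hep-th/0210051; see also
hep-th/0210174.
\bibitem{2} G. 't Hooft, Nucl. Phys. {\bf B79} (1974) 276; A. M. Polyakov, JETP
Lett. {\bf 20} (1974) 194.
\bibitem{3} M. K. Prasad and C. M. Sommerfield, Phys. Rev. Lett. {\bf 35} (1975)
760; E. B. Bogomolny, Sov. J. Nucl. Phys. {\bf 24} (1976) 449.
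\bibitem{4} D. Maison, Nucl. Phys. {\bf B182} (1981) 144.
\bibitem{5} D. Stuart, Commun. Math. Phys. {\bf 166} (1994) 149.
\bibitem{6} Yu. S. Tyupkin, V. A. Fateev and A. S. Shvarts, Theor. Math. Phys.
{\bf 26} (1976) 270; J. H. Rawnsley, J. Phys. {\bf A10} (1977) L139.
\bibitem{7} J. B. McLeod and C. B. Wang, math-ph/9902002.
\bibitem{8} P. Forg\'acs, N. Obadia and S. Reuillon, hep-th/0412057.
\bibitem{9} G. V. Dunne and E. Shinn, arXiv:2602.17583; M. Malinsk\'y,
arXiv:2606.02810.
\bibitem{10} J. Baacke, Z. Phys. {\bf C53} (1992) 399.
\bibitem{11} G. Androulakis and S. Dostoglou, Nonlinearity {\bf 11} (1998) 377,
Theorem 5.6, as quoted in [12].
\bibitem{12} M. Badran, arXiv:2610.35837, Section 2.
\bibitem{13} N. Aronszajn, J. Math. Pures Appl. {\bf 36} (1957) 235.
\bibitem{14} H. Berestycki and L. Nirenberg, Bol. Soc. Brasil. Mat. {\bf 22}
(1991) 1.
\bibitem{15} P. Mironescu, J. Funct. Anal. {\bf 130} (1995) 334; S. Gustafson and
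I. M. Sigal, Commun. Math. Phys. {\bf 212} (2000) 257.
\end{thebibliography}

\end{document}
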